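\documentclass[12pt,notitlepage]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathpazo}
\usepackage{natbib}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{A Competitive Limit Theorem for Finite Bargaining Markets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study decentralized bargaining in a finite market for an indivisible good, with arbitrary values and costs. Markov perfect equilibria of small markets of this kind can be noncompetitive. We prove that in large markets with small frictions all of them are approximately competitive, without assuming anonymity or that a single agent has little effect on the others. With $N$ agents, uniform random matching, and discount factor $\delta\le 1$, equilibrium payoffs are on average within $4\,(1/N+N(1-\delta))^{1/16}$ of the price-taking payoffs at one common price. The per capita welfare loss obeys the same bound. When there are many agents near the margin, with high probability every transaction takes place near the competitive price.
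\end{abstract}

\newpage

\section{Introduction}

We consider a market in which finitely many buyers and sellers trade identical units of an indivisible good. Each agent wants to trade one unit, and values and costs may differ across agents. There is no auctioneer. In each period a buyer and a seller meet at random, and one of them names a price. If the other accepts, they trade and leave. Otherwise both wait for further meetings. No new agents arrive.

A basic question in the strategic foundations of competition is whether such a market becomes competitive when it is large and delay is cheap. With a continuum of agents it does \citep{Gale87}. In a continuum model, however, no individual can affect the rest of the market, and this is much of what a theory of competition should explain. In a finite market the others can react to what one agent does. \cite{RW90} show that such reactions sustain a continuum of noncompetitive equilibria, however many agents there are. They also show that these equilibria disappear under Markov strategies, provided that all buyers are alike and all sellers are alike. \cite{GS06} show that the proviso matters: with heterogeneous values, small markets have Markov perfect equilibria with dispersed prices and inefficient trades.

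These results leave open whether the Markov perfect equilibria of \emph{large} finite heterogeneous markets are approximately competitive. The difficulty is that a Markov strategy may depend in any way on the set of remaining agents. The departure of one person can therefore change everybody's behavior. Moreover, a large market becomes small as agents leave, and any agent can wait for the noncompetitive terms that may prevail at the end.

We answer the question in the affirmative. Our argument tracks reservation prices, which are determined by what agents expect in the submarkets that may follow a disagreement. A buyer and a seller \emph{block} if the buyer's reservation price exceeds the seller's. We need to show that there is little blocking, and we start from two properties that hold at every market size.

First, the members of a blocking pair have many profitable offers to make. Second, an agent who is willing to trade with many more partners than her rivals can absorb is protected by competition: her position cannot get much worse. Together these properties bound the speed at which blocking agents leave by the rate at which they gain from making offers. An agent who gains from making offers must expect her position to erode, so the gap within a blocking pair tends to widen. For a suitable moment of the gaps, the widening outweighs the departures. Substantial blocking would thus persist and generate more gains than there is surplus.

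Our main results are a limit theorem for payoffs and a limit theorem for transaction prices. Theorem \ref{thm:limit} says that in every Markov perfect equilibrium, payoffs are close on average to the price-taking payoffs at a single price, and almost all of the surplus is realized. The bound is explicit and does not depend on the values and costs. It vanishes whenever $N\to\infty$ and $N(1-\delta)\to0$, where $N$ is the number of agents and $\delta$ is the discount factor. It covers $\delta=1$, and it allows unequal meeting probabilities and bargaining powers as long as their ratios are bounded. Theorem \ref{thm:prices} concerns markets with many agents near the margin. There the conclusion holds for every agent and, with high probability, for every transaction.

Besides \cite{RW90} and \cite{GS06}, the closest predecessor of this paper is \cite{Gale00}, who sets out the program of deriving competition from large finite bargaining games. He proves a competitive limit theorem for exchange economies with divisible goods. It applies to Markov equilibria that satisfy his Continuity Principle, which says roughly that the effect of one agent on the others vanishes as the economy grows. This is a hypothesis about the equilibria themselves. Our economy is different and simpler, and we impose nothing on the equilibrium beyond the Markov property. \cite{Sabourian04} and \cite{GS05} take another route, and obtain competitive outcomes in finite markets by making complex strategies costly.

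Limit theorems with a continuum of agents include \cite{Gale86,Gale87}, \cite{BH88}, \cite{SS07}, and \cite{Lauermann13}. For a fixed finite market, \cite{AM12} and \cite{EN19} study Markov equilibria of games like ours, with networks or pair-specific surpluses. They find mismatch and delay even among very patient agents. \cite{EN19} trace mismatch to the fear of a deteriorating bargaining position, which is the force we quantify.

Two steps of our proof adapt known ideas. Proposition \ref{prop:protect} is a quantitative version of the argument by which \cite{RW90} show that the long side of a market loses its surplus. Lemma \ref{lem:integral}(c) is a variance bound on the average influence of individuals, in the spirit of \cite{FLP98} and \cite{AS00}. Here the noise that limits influence comes from random matching itself.

We proceed as follows. Section \ref{sec:prelim} describes the market and its competitive outcomes, and Section \ref{sec:game} defines the bargaining game. Section \ref{sec:results} contains the results and their proofs. Section \ref{sec:concl} lists the questions that remain.

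\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}

Let $I$ be the set of buyers and $J$ the set of sellers, both finite and nonempty. Write $S_0=I\cup J$ and $N=|S_0|$. Buyer $i$ has value $b_i\in[0,1]$, and seller $j$ has cost $c_j\in[0,1]$. The letters $i$ and $j$ always denote a buyer and a seller, while $k$ and $l$ denote agents of either kind. We write $z^+=\max\{z,0\}$.

A \textbf{state}, or submarket, is a set $S\subseteq S_0$ obtained by deleting equally many buyers and sellers. A pair $e=\{i,j\}$ consists of one buyer and one seller, and $S-e$ is the state left when $e\subseteq S$ departs. A state is \textbf{reachable} from $S$ if it is obtained from $S$ by deleting zero or more disjoint pairs $\{i,j\}$ with $b_i\ge c_j$.

Replacing every value, cost, and price $p$ by $1-p$ exchanges the roles of buyers and sellers. We use this symmetry to prove some statements for one side only.

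\subsection{Competitive outcome}

Let $V(S)$ be the largest total surplus $\sum(b_i-c_j)$ over all sets of disjoint pairs in $S$. The \textbf{price-taking payoffs} at a price $p$ are
\[
w_i(p)=(b_i-p)^+,\qquad w_j(p)=(p-c_j)^+ .
\]
Let $b_{(s)}$ be the $s$-th highest value and $c_{(s)}$ the $s$-th lowest cost in $S$. We use the standard identity (see \citealp{SS72})\footnote{Since $b_i-c_j\le w_i(p)+w_j(p)$, we have $V(S)\le\sum_{k\in S}w_k(p)$ for all $p$. Equality holds when we pair $b_{(s)}$ with $c_{(s)}$ as long as $b_{(s)}>c_{(s)}$ and take $p$ where the demand and supply schedules cross.}
\begin{equation}\label{eq:dual}
V(S)=\min_{p\in[0,1]}\sum_{k\in S}w_k(p)=\sum_{s}\bigl(b_{(s)}-c_{(s)}\bigr)^+ ,
\end{equation}
where $s$ runs up to the size of the smaller side of $S$.

\begin{definition}
A price $p\in[0,1]$ is \textbf{competitive} for $S$ if $\sum_{k\in S}w_k(p)=V(S)$. The vector $(w_k(p))_{k\in S}$ is then a competitive payoff vector.
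\end{definition}

These are exactly the market-clearing prices. The difference $\sum_{k\in S}w_k(p)-V(S)$ measures how far a price $p$ is from clearing the market.

\begin{example}\label{ex:four}
Let $I=\{1,2\}$ and $J=\{3,4\}$, with $b_1=1$, $b_2=3/4$, $c_3=0$, and $c_4=1/4$. The competitive prices form the interval $[1/4,3/4]$. At each of them, buyer $1$ receives $1/4$ more than buyer $2$.
\end{example}

\section{The bargaining game}\label{sec:game}

\subsection{Definition}

The game starts at $S_0$ and is played in periods $0,1,2,\dots$ under complete information. Suppose the current state $S$ contains a buyer and a seller. At most one meeting takes place in the period. For agents $k,l\in S$ on opposite sides, let $\pi_{kl}(S)$ be the probability that they meet and that $k$ is the proposer. The proposer names a price $p\in[0,1]$. If the responder accepts, the two trade and leave. If not, the state remains $S$.

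Agents share a discount factor $\delta\in(0,1]$. A trade at price $p$ in period $t$ gives $\delta^t(b_i-p)$ to the buyer and $\delta^t(p-c_j)$ to the seller. An agent who never trades receives zero.

We assume that there is a constant $\kappa\ge1$, and for each state a number $\lambda(S)\ge1/N^2$, such that
\begin{equation}\label{eq:match}
\lambda(S)\le\pi_{kl}(S)\le\kappa\lambda(S)\qquad\text{for all $k,l\in S$ on opposite sides.}
\end{equation}
Under \textbf{uniform random matching}, a remaining pair is drawn uniformly and a fair coin selects the proposer. This satisfies \eqref{eq:match} with $\kappa=1$.

\begin{definition}
A \textbf{Markov perfect equilibrium} (MPE) is a subgame perfect equilibrium, possibly in mixed strategies, in which
\begin{enumerate}
\item each offer depends only on the state, the proposer, and the responder; and
\item each response depends only on these and on the price offered.
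\end{enumerate}
\end{definition}

The state records names, so an MPE may treat agents with equal values differently.\footnote{For $\delta<1$, an MPE exists by the usual fixed-point argument; see \cite{AM12} and \cite{EN19}. Our proofs do not use this fact.} Given an MPE, let $u_k(S)$ be the expected payoff of $k\in S$ in the subgame that starts at $S$, evaluated at the start of that subgame. An agent avoids any loss by rejecting all offers and always naming the price that is best for her. Hence
\[
0\le u_i(S)\le b_i,\qquad 0\le u_j(S)\le1-c_j .
\]

Our bounds are expressed through the two numbers
\[
\theta=\frac1N+N(1-\delta),\qquad \varepsilon=4\,\theta^{1/(16\kappa)} .
\]
The first term of $\theta$ reflects the thinness of the market. The second is the cost of waiting $N$ periods, which is the order of the time between two meetings of an agent in a balanced market.

\subsection{Illustrative examples}

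The first example shows the kind of small-market failure found by \cite{GS06}. The second shows that under a different matching technology, size alone does not remove it.

\begin{example}\label{ex:mpe}
Take the market of Example \ref{ex:four}, with uniform random matching and $\delta=1$. When two agents remain, let each propose the midpoint of their value and cost, and accept exactly the prices at least as good as that.

When all four are present, give agents $1$ and $4$ the threshold $9/16$, and agents $2$ and $3$ the threshold $7/16$. A responder accepts exactly the prices at least as good as her threshold. A proposer names the responder's threshold, except in the pair $\{2,4\}$, where she names her own and is rejected.

The first trade is equally likely to be made by $\{1,3\}$, $\{1,4\}$, or $\{2,3\}$. Therefore
\[
u_1=\frac13\Bigl(\frac12+\frac7{16}+\frac38\Bigr)=\frac7{16},\qquad
u_2=\frac13\Bigl(\frac14+\frac38+\frac5{16}\Bigr)=\frac5{16},
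\]
and $u_3=u_1$, $u_4=u_2$ by symmetry. Every agent is indifferent between waiting and trading at her threshold, so these strategies form an MPE. Its payoffs are not competitive, since $u_1-u_2=1/8$. Note also that agents $1$ and $3$ together receive $7/8$, although they could share a surplus of $1$.
\end{example}

\begin{example}\label{ex:simul}
Take $n$ copies of each agent in Example \ref{ex:four}, and let $\delta<1$. Suppose that in every period \emph{all} remaining agents are paired uniformly at random, and that the pairs bargain simultaneously. Let each proposer offer the responder a payoff of $\delta(b_i-c_j)/2$, and let responders accept exactly the offers that give them at least this much.

A pair that disagrees is alone in the next period, where each member expects $(b_i-c_j)/2$. So these strategies form a Markov equilibrium. High-value buyers receive only $1/8$ more than low-value buyers, whatever $n$ and $\delta$ are.
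\end{example}

\subsection{Discussion on the assumptions}

Example \ref{ex:mpe} shows that the market must be large. Example \ref{ex:simul} shows why we let pairs meet one at a time: an agent who rejects an offer must have a market to return to. The equilibria of \cite{RW90} show that the Markov property cannot simply be dropped.

The condition $N(1-\delta)\to0$ is also needed. Suppose there are $N/2$ buyers of value $1$ and $N/2$ sellers of cost $0$. At most one trade occurs per period, so payoffs sum to at most $\sum_{t<N/2}\delta^t$. The ratio of this sum to $V(S_0)=N/2$ tends to one only if $N(1-\delta)\to0$.

\section{Results}\label{sec:results}

\subsection{General results}

Fix an MPE. For $k\in S$, let $x_k(S)=\delta u_k(S)$ be her payoff from disagreement. Define the \textbf{reservation prices} and their gaps by
\[
R_i(S)=b_i-x_i(S),\qquad R_j(S)=c_j+x_j(S),
\]
\[
g_{ij}(S)=g_{ji}(S)=\bigl(R_i(S)-R_j(S)\bigr)^+ .
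\]
Thus $0\le R_i\le b_i$, $c_j\le R_j\le1$, and $0\le g_{ij}\le1$. We omit the argument $S$ when it is clear. Sums over agents and pairs range over those in the current state, and in a sum of terms $g_{kl}$ over $l$, agent $l$ ranges over the side opposite to $k$.

Let $q_e(S)$ be the probability that the pair $e$ trades in a period that starts at $S$. It is convenient to rescale one-period quantities as follows:
\[
r_e=\frac{q_e}{N\lambda},\qquad h_k=\sum_{e\ni k}r_e,\qquad
G_k=\frac1{N\lambda}\sum_l\pi_{kl}\,g_{kl},\qquad d_k=\frac{(1-\delta)u_k}{N\lambda}.
\]
We call $h_k$ the \textbf{exit rate} of agent $k$ and $G_k$ her \textbf{gain rate}. By \eqref{eq:match} and $\lambda\ge1/N^2$,
\begin{equation}\label{eq:bounds}
r_e\le\frac{2\kappa}N,\qquad h_k\le2\kappa,\qquad G_k\ge\frac1N\sum_lg_{kl},\qquad0\le d_k\le\theta .
\end{equation}
For a function $f$ of the state, write $\Delta_ef(S)=f(S-e)-f(S)$.

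We begin with the standard equilibrium conditions. Equation \eqref{eq:bellman} says that an agent's gain rate, net of the cost of delay, equals the rate at which other agents' trades erode her position.

\begin{lemma}\label{lem:basic}
At every state $S$:
\begin{enumerate}
\item[(a)] almost surely, a trade between $i$ and $j$ has a price $p$ with $R_j\le p\le R_i$;
\item[(b)] $\sum_{k\in S}u_k(S)\le V(S)$;
\item[(c)] for every $k\in S$,
\begin{equation}\label{eq:bellman}
-\sum_{e\not\ni k}r_e\,\Delta_ex_k=G_k-d_k .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $i$ proposes to $j$; the other case is symmetric. A rejection leaves the state unchanged, so $j$ accepts every price above $R_j$ and rejects every price below it. Hence no offer gives $i$ more than $\max\{x_i,b_i-R_j\}=x_i+g_{ij}$.

If $R_i>R_j$, she can come arbitrarily close to this payoff. In equilibrium she therefore attains it, which requires trade at the price $R_j$. If $R_i\le R_j$, she secures at least $x_i$ by naming the price $0$, so she receives exactly $x_i$. Trade is then possible only at the price $R_i=R_j$. This proves (a). It also shows that the proposer always receives her disagreement payoff plus $g_{ij}$, and that the responder receives her disagreement payoff.

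By (a), every trade has nonnegative surplus. Discounting thus cannot raise the total payoff above $V(S)$, which gives (b).

Finally, conditioning on the events of the first period yields
\[
u_k=x_k+\sum_l\pi_{kl}\,g_{kl}+\sum_{e\not\ni k}q_e\,\Delta_ex_k .
\]
Since $u_k-x_k=(1-\delta)u_k$, dividing by $N\lambda$ gives (c).
\end{proof}

By (a), equilibrium play from $S$ visits only states that are reachable from $S$.

For a price $a$, define
\[
H(S,a)=\{i\in S:b_i\ge a\},\qquad L(S,a)=\{j\in S:c_j\le a\},
\]
and let $M(S,a)=|H(S,a)|+|L(S,a)|$. The next result shows that a blocking pair has a high gain rate whenever many agents could trade at the midpoint of its two reservation prices.

\begin{proposition}\label{prop:gain}
Suppose $R_i(S)>R_j(S)$, and let $a=(R_i(S)+R_j(S))/2$. Then
\[
G_i+G_j\ge\frac{g_{ij}\,M(S,a)}{2N}.
\]
\end{proposition}

\begin{proof}
Write $H=H(S,a)$ and $L=L(S,a)$. By \eqref{eq:dual} and Lemma \ref{lem:basic}(b),
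\[
\sum_{k\in H}(R_k-a)+\sum_{l\in L}(a-R_l)=\sum_{k\in S}w_k(a)-\sum_{k\in H\cup L}x_k\ge V(S)-\sum_{k\in S}u_k\ge0 .
\]
Since $R_i=a+g_{ij}/2$ and $R_j=a-g_{ij}/2$, it follows from \eqref{eq:bounds} that
\[
N(G_i+G_j)\ge\sum_{l\in L}(R_i-R_l)+\sum_{k\in H}(R_k-R_j)\ge\frac{g_{ij}}2\bigl(|H|+|L|\bigr).\qedhere
\]
\end{proof}

The same number $M(S,a)$ bounds exit rates, with one exception. Call agent $k\in S$ \textbf{protected} at $S$ if
\[
x_k(S')\ge x_k(S)-\sqrt\theta\qquad\text{for every $S'\ni k$ reachable from $S$.}
\]
Let $\chi_k(S)=1$ if she is protected, and $\chi_k(S)=0$ otherwise.

\begin{proposition}\label{prop:protect}
Let $k\in S$ be a buyer with $R_k(S)\ge a$ or a seller with $R_k(S)\le a$. If $k$ is not protected at $S$, then
\[
h_k(S)\le2\kappa\Bigl(\frac{M(S,a)}N+\sqrt\theta\Bigr).
\]
\end{proposition}

\begin{proof}
By symmetry, let $k$ be a buyer. Put $p=R_k(S)$, $H=H(S,a)$, and
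\[
K=\{j\in S:a<c_j\le p\}.
\]
By Lemma \ref{lem:basic}(a), at $S$ she trades only with sellers in $L(S,a)\cup K$. In view of \eqref{eq:bounds}, it suffices to show that $|K|\le|H|+\sqrt\theta N$. We suppose the contrary and show that $k$ is protected.

A seller in $K$ has nonnegative surplus only with buyers in $H$. So every state $S'$ reachable from $S$ satisfies
\begin{equation}\label{eq:excess}
|K\cap S'|-|H\cap S'|>\sqrt\theta N .
\end{equation}
Let $y$ be the maximum of $R_i(S')-p$ over all states $S'$ reachable from $S$ and all buyers $i\in S'$. Then $y\ge0$. Fix $S'$ and $i$ that attain the maximum.

In the subgame starting at $S'$, every price paid is at most $p+y$. For $j\in K\cap S'$, let $\alpha_j$ be the probability that $j$ ever trades in this subgame. Then $x_j(S')\le\alpha_j(p+y-c_j)$, and since $c_j\le p$,
\[
R_j(S')\le c_j+\alpha_j(p-c_j)+\alpha_jy\le p+\alpha_jy .
\]
Thus $g_{ij}(S')\ge(1-\alpha_j)y$. These sellers trade with distinct buyers in $H\cap S'$, so $\sum_{j\in K\cap S'}\alpha_j\le|H\cap S'|$. By \eqref{eq:bounds} and \eqref{eq:excess},
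\[
G_i(S')\ge\frac yN\sum_{j\in K\cap S'}(1-\alpha_j)\ge\sqrt\theta\,y .
\]

On the other hand, maximality gives $\Delta_eR_i(S')\le0$ whenever $i\notin e$ and $r_e(S')>0$. Since $\Delta_eR_i=-\Delta_ex_i$, Equation \eqref{eq:bellman} yields $G_i(S')\le d_i(S')\le\theta$. Hence $y\le\sqrt\theta$. In particular, $R_k$ exceeds $p$ by at most $\sqrt\theta$ at every reachable state that contains $k$. So $k$ is protected.
\end{proof}

Combining the two propositions eliminates $M(S,a)$ and gives the inequality on which the limit theorem rests.

\begin{corollary}\label{cor:key}
For every state $S$ and all $i,j\in S$,
\[
g_{ij}(h_i+h_j)\le8\kappa(G_i+G_j)+2\kappa\,g_{ij}\bigl(2\sqrt\theta+\chi_i+\chi_j\bigr).
\]
\end{corollary}

\begin{proof}
We may assume $g_{ij}>0$. Let $a=(R_i+R_j)/2$. For $k\in\{i,j\}$ we have $h_k\le2\kappa(M(S,a)/N+\sqrt\theta+\chi_k)$. This follows from Proposition \ref{prop:protect} if $\chi_k=0$, and from \eqref{eq:bounds} if $\chi_k=1$. Add the two inequalities, multiply by $g_{ij}$, and apply Proposition \ref{prop:gain}.
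\end{proof}

\subsection{Competitive limit}

We now show that every MPE is approximately competitive, in the initial market and in every submarket. Recall that $\varepsilon=4\,(1/N+N(1-\delta))^{1/(16\kappa)}$.

\begin{theorem}\label{thm:limit}
For every MPE and every state $S$, there is a price $P\in[0,1]$ such that
\[
\sum_{k\in S}\bigl|u_k(S)-w_k(P)\bigr|\le\varepsilon N .
\]
Moreover,
\[
0\le V(S)-\sum_{k\in S}u_k(S)\le\varepsilon N
\qquad\text{and}\qquad
0\le\sum_{k\in S}w_k(P)-V(S)\le\varepsilon N .
\]
\end{theorem}

The first inequality is a law of one price for expected payoffs. The other two say that mismatch and delay together waste little surplus, and that $P$ nearly clears the market.

The proof measures blocking by
\[
\Phi(S)=\frac1{N^2}\sum_{i,j\in S}g_{ij}(S)^m,\qquad m=8\kappa .
\]
A term of this sum disappears at rate at most $h_i+h_j$. While it survives, its gap grows at a rate of about $G_i+G_j$. Corollary \ref{cor:key} and the choice of $m$ make the second effect dominate, so $\Phi$ can hardly fall in expectation. But the time average of $\Phi$ is small, because cumulative gains are bounded. Hence $\Phi$ is small from the start. The main error in this calculation comes from the effect of one agent's exit on another agent's payoff. This effect can be large, but we show that its average is small.

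\begin{proof}[Proof of Theorem \ref{thm:limit}]
Since $\sum_ku_k(S)\le V(S)\le\sum_kw_k(P)$, the first inequality implies the other two. It is trivial if $\theta>1$, so assume $\theta\le1$ and put $T=1/\sqrt\theta$.

Let $(X_t)_{t\ge0}$ be the continuous-time Markov chain that starts at $S$ and jumps from a state $S'$ to $S'-e$ at rate $r_e(S')$. Its generator is $\mathcal Af=\sum_er_e\Delta_ef$. Define
\[
D_k=\sum_{e\not\ni k}r_e\,|\Delta_ex_k| .
\]
At states that do not contain $k$, set $G_k$, $d_k$, $\chi_k$, $D_k$, and $\Delta_ex_k$ equal to zero. All integrands below are evaluated at $X_t$.

\begin{lemma}\label{lem:integral}
For every $k\in S$,
\[
\text{(a) }\ \E\!\int_0^T\!G_k\,dt\le2,\qquad
\text{(b) }\ \E\!\int_0^T\!\chi_kG_k\,dt\le2\sqrt\theta,\qquad
\text{(c) }\ \E\!\int_0^T\!D_k\,dt\le2\sqrt N .
\]
\end{lemma}

\begin{proof}
Let $Y_t=x_k(X_t)$ as long as $k\in X_t$. After $k$ leaves, keep $Y_t$ at its last value. Then $Y_t\in[0,1]$, and $Y$ moves only when a pair $e\not\ni k$ leaves while $k$ is present, in which case it moves by $\Delta_ex_k$. The process $(X_t,Y_t)$ is a finite Markov chain. By Dynkin's formula and \eqref{eq:bellman},
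\begin{equation}\label{eq:mart}
Y_s+\int_0^s(G_k-d_k)\,dt\qquad\text{is a martingale in $s$.}
\end{equation}
Hence $\E\int_0^TG_k\,dt\le1+\theta T\le2$, which is (a).

For (b), let $\tau$ be the first time in $[0,T]$ at which $\chi_k(X_t)=1$, and let $\tau=T$ if there is no such time. If $\tau<T$, then $Y_T$ is the value of $x_k$ at a state that contains $k$ and is reachable from $X_\tau$. So in all cases $Y_\tau-Y_T\le\sqrt\theta$. Optional stopping in \eqref{eq:mart} gives
\[
\E\int_0^T\chi_kG_k\,dt\le\E\int_\tau^TG_k\,dt\le\E[Y_\tau-Y_T]+\theta T\le2\sqrt\theta .
\]

For (c), apply Dynkin's formula to $Y_t^2$. Using \eqref{eq:bellman} and (a), we obtain
\[
\E\int_0^T\sum_{e\not\ni k}r_e(\Delta_ex_k)^2\,dt=\E[Y_T^2]-Y_0^2+2\,\E\int_0^TY_t(G_k-d_k)\,dt\le5 .
\]
The chain makes at most $N/2$ jumps, so $\E\int_0^T\sum_er_e\,dt\le N/2$. By the Cauchy--Schwarz inequality, $\E\int_0^TD_k\,dt\le\sqrt{5N/2}\le2\sqrt N$.
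\end{proof}

\begin{lemma}\label{lem:drift}
At every state,
\[
\mathcal A\Phi\ge-\frac{2\kappa}N\sum_k\bigl(\sqrt\theta+\chi_k\bigr)G_k-4\kappa\theta-\frac{8\kappa}{N^2}\sum_kD_k .
\]
\end{lemma}

\begin{proof}
Fix $i$ and $j$ in the current state. The term $g_{ij}^m$ disappears when a pair containing $i$ or $j$ leaves. This happens at rate at most $h_i+h_j$. When any other pair $e$ leaves, $R_i-R_j$ changes by $-\Delta_ex_i-\Delta_ex_j$. Since $z\mapsto(z^+)^m$ is convex,
\begin{equation}\label{eq:gen}
N^2\mathcal A\Phi\ge\sum_{i,j}\Bigl[-m\,g_{ij}^{m-1}\sum_{e:\,i,j\notin e}r_e(\Delta_ex_i+\Delta_ex_j)-g_{ij}^m(h_i+h_j)\Bigr].
\end{equation}

For $k$ and $l$ on opposite sides, let $D_{kl}=\sum_{e:\,l\in e,\,k\notin e}r_e|\Delta_ex_k|$. Every pair has exactly one member on the side opposite to $k$, so $\sum_lD_{kl}=D_k$. By \eqref{eq:bellman},
\[
-\sum_{e:\,i,j\notin e}r_e\Delta_ex_i=G_i-d_i+\sum_{e:\,j\in e,\,i\notin e}r_e\Delta_ex_i\ge G_i-\theta-D_{ij},
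\]
and the same holds with $i$ and $j$ interchanged. As $g_{ij}\le1$, the bracket in \eqref{eq:gen} is therefore at least
\[
g_{ij}^{m-1}\bigl[m(G_i+G_j)-g_{ij}(h_i+h_j)\bigr]-m\,(2\theta+D_{ij}+D_{ji}).
\]
By Corollary \ref{cor:key}, $m=8\kappa$, and $g_{ij}^m\le g_{ij}$, this is at least
\[
-2\kappa\,g_{ij}\bigl[(\sqrt\theta+\chi_i)+(\sqrt\theta+\chi_j)\bigr]-16\kappa\theta-8\kappa(D_{ij}+D_{ji}).
\]
Now sum over the pairs $\{i,j\}$, of which there are at most $N^2/4$. Use $\sum_lg_{kl}\le NG_k$ and $\sum_lD_{kl}=D_k$, and divide by $N^2$.
\end{proof}

We return to the theorem. By Dynkin's formula and the two lemmas, for every $t\in[0,T]$,
\[
\Phi(S)-\E\,\Phi(X_t)\le2\kappa\bigl(2\sqrt\theta+2\sqrt\theta\bigr)+4\kappa\theta T+\frac{16\kappa}{\sqrt N}\le28\kappa\sqrt\theta ,
\]
where the last step uses $1/N\le\theta$. Also, $\Phi\le N^{-2}\sum_{i,j}g_{ij}\le(2N)^{-1}\sum_kG_k$. So Lemma \ref{lem:integral}(a) gives
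\[
\frac1T\int_0^T\E\,\Phi(X_t)\,dt\le\frac1T=\sqrt\theta .
\]
Averaging the previous inequality over $t\in[0,T]$ and using $29\kappa\le2^{8\kappa}$, we obtain
\begin{equation}\label{eq:phi}
\Phi(S)\le29\kappa\sqrt\theta\le(\varepsilon/2)^m .
\end{equation}

It remains to find the price $P$. Let $z_s$ be the positive part of the difference between the $s$-th highest reservation price of a buyer and the $s$-th lowest reservation price of a seller in $S$. At least $s^2$ pairs have $g_{ij}\ge z_s$, so $s^2z_s^m\le N^2\Phi(S)$. Here $s\le N/2$ and $2/m\le1/4$. Thus \eqref{eq:phi} implies
\[
\sum_sz_s\le\frac\varepsilon2\sum_{s\le N/2}\Bigl(\frac Ns\Bigr)^{1/4}\le\frac\varepsilon2\int_0^{N/2}\Bigl(\frac Ns\Bigr)^{1/4}ds\le\frac{\varepsilon N}2 .
\]
Apply \eqref{eq:dual} with reservation prices in place of values and costs. This gives $P\in[0,1]$ such that
\[
\sum_i(R_i-P)^++\sum_j(P-R_j)^+=\sum_sz_s\le\frac{\varepsilon N}2 .
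\]
For a buyer, $w_i(P)=(R_i+x_i-P)^+\le(R_i-P)^++u_i$. Similarly, $w_j(P)\le(P-R_j)^++u_j$ for a seller. Hence $\sum_k(w_k(P)-u_k)^+\le\varepsilon N/2$. Since $\sum_k(w_k(P)-u_k)\ge0$, we conclude that
\[
\sum_k|u_k-w_k(P)|\le2\sum_k\bigl(w_k(P)-u_k\bigr)^+\le\varepsilon N .\qedhere
\]
\end{proof}

\subsection{Thick-margin case}

Theorem \ref{thm:limit} concerns expected payoffs, averaged over agents. We can say more when a positive fraction of the agents are narrowly excluded at the competitive price. These agents mostly stay in the market, and they discipline every negotiation, including the last one.

\begin{theorem}\label{thm:prices}
Let $p^*$ be a competitive price for $S_0$. Let $\eta,\sigma\in(0,1]$, and put
\[
\xi=\frac{3\varepsilon}{\sigma\,\eta^{1+8\kappa/\sigma}} .
\]
Suppose at least $\sigma N$ sellers have costs in $[p^*+\eta,\,p^*+2\eta]$. Then in every MPE:
\begin{enumerate}
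\item with probability at least $1-\xi$, all trades take place at prices below $p^*+3\eta$; and
\item if $\xi<1$, then $u_i(S_0)\ge w_i(p^*)-3\eta$ for every buyer $i$.
\end{enumerate}
The symmetric statements hold if at least $\sigma N$ buyers have values in $[p^*-2\eta,\,p^*-\eta]$.
\end{theorem}

The idea is that a buyer can have a high reservation price only if many of the excluded sellers are expected to trade. That would be inefficient, so by Theorem \ref{thm:limit} such expectations rarely arise.

\begin{proof}[Proof of Theorem \ref{thm:prices}]
We may assume $\xi<1$, and hence $\theta\le1$. Put $p=p^*+2\eta$ and $\nu=8\kappa/\sigma$. Let $K$ be the set of sellers with costs in $[p^*+\eta,p]$. For $j\in K\cap S$, let $\alpha_j(S)$ be the probability that $j$ ever trades in the subgame starting at $S$. For $j\in K\setminus S$, let $\alpha_j(S)=1$. Define
\[
F(S)=\frac1{|K|}\sum_{j\in K}\alpha_j(S).
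\]
This is the conditional expectation of the fraction of $K$ that trades during the whole game. So $F$ is a nonnegative martingale along the play, and $\sum_er_e\Delta_eF=0$ at every state.

The undiscounted surplus from all trades is the sum of $b_i-p^*$ over the buyers who trade, plus the sum of $p^*-c_j$ over the sellers who trade. It is thus at most $V(S_0)$ minus $\eta$ times the number of sellers in $K$ who trade. Its expectation is at least $\sum_ku_k(S_0)$. By Theorem \ref{thm:limit}, $\eta|K|F(S_0)\le\varepsilon N$, and therefore
\begin{equation}\label{eq:F0}
F(S_0)\le\frac\varepsilon{\eta\sigma}.
\end{equation}

\begin{lemma}\label{lem:barrier}
For every state $S$ and every buyer $i\in S$,
\[
\bigl((R_i(S)-p)^+\bigr)^\nu\le2F(S)+\frac{4\theta}\sigma .
\]
\end{lemma}

\begin{proof}
Fix $i$, and let $S$ maximize $\psi=((R_i-p)^+)^\nu-2F$ among the states that contain $i$. We must show that $\psi(S)\le4\theta/\sigma$, so suppose $\psi(S)>0$. Then $y=R_i(S)-p$ lies in $(0,1]$, and $F(S)<y^\nu/2\le y/2$.

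For $j\in K\cap S$ we have $R_j\le p+\alpha_j$, and so $g_{ij}\ge y-\alpha_j$. For $j\in K\setminus S$ we have $y-\alpha_j\le0$. Hence
\[
G_i\ge\frac1N\sum_{j\in K}(y-\alpha_j)=\frac{|K|}N\,(y-F)\ge\frac{\sigma y}2 .
\]
Since $F$ is nonnegative at every state,
\[
\sum_{e\not\ni i}r_e\Delta_eF=-\sum_{e\ni i}r_e\Delta_eF\le h_iF(S)\le\kappa y^\nu .
\]
By maximality, convexity, and \eqref{eq:bellman},
\[
0\ge\sum_{e\not\ni i}r_e\Delta_e\psi\ge\nu y^{\nu-1}(G_i-d_i)-2\kappa y^\nu\ge4\kappa y^\nu-\nu\theta-2\kappa y^\nu .
\]
Thus $\psi(S)\le y^\nu\le\nu\theta/(2\kappa)=4\theta/\sigma$.
\end{proof}

The process $2F+4\theta/\sigma$ is a nonnegative martingale. By \eqref{eq:F0} and $4\theta\le\varepsilon$, its initial value is at most $3\varepsilon/(\eta\sigma)=\xi\eta^\nu$. By the maximal inequality, it stays below $\eta^\nu$ forever with probability at least $1-\xi$. On this event, Lemma \ref{lem:barrier} gives $R_i<p^*+3\eta$ for every remaining buyer at every state visited. The first statement now follows from Lemma \ref{lem:basic}(a). The event has positive probability and $S_0$ is always visited, so $u_i(S_0)\ge b_i-R_i(S_0)>b_i-p^*-3\eta$. Together with $u_i(S_0)\ge0$, this gives the second statement.
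\end{proof}

Finally, we state the two theorems in the customary limit form. Consider a sequence of markets with a common $\kappa$, along which $N\to\infty$ and $N(1-\delta)\to0$. Give each agent mass $1/N$, and suppose that the distributions of values and costs converge weakly to measures $\mu_I$ and $\mu_J$. The competitive prices of the limit market are the minimizers on $[0,1]$ of
\[
f(p)=\int(b-p)^+\,d\mu_I(b)+\int(p-c)^+\,d\mu_J(c).
\]

\begin{corollary}\label{cor:limit}
Suppose the limit market has a unique competitive price $\bar p$. Then along every sequence of MPEs,
\[
\frac1N\sum_{k}\bigl|u_k(S_0)-w_k(\bar p)\bigr|\to0 .
\]
If, in addition, $\bar p$ is an interior point of the supports of both $\mu_I$ and $\mu_J$, then $\max_k|u_k(S_0)-w_k(\bar p)|\to0$, and the largest distance between a transaction price and $\bar p$ converges to zero in probability.
\end{corollary}

\begin{proof}
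The functions $p\mapsto N^{-1}\sum_kw_k(p)$ are $1$-Lipschitz and converge pointwise to $f$, so they converge uniformly. The price $P$ of Theorem \ref{thm:limit} minimizes such a function up to $\varepsilon$, and a competitive price $p^*$ minimizes it exactly. Since $\varepsilon\to0$, both prices converge to $\bar p$. As each $w_k$ is $1$-Lipschitz, the first claim follows.

Now assume the condition on the supports, and fix a small $\eta>0$. The interval $(\bar p+4\eta/3,\,\bar p+5\eta/3)$ has positive $\mu_J$-measure, and its mirror image about $\bar p$ has positive $\mu_I$-measure. So there is $\sigma>0$ for which both hypotheses of Theorem \ref{thm:prices} eventually hold, and $\xi\to0$. With probability at least $1-2\xi$, all transaction prices are then within $3\eta$ of $p^*$. This implies $u_k(S_0)\le w_k(p^*)+3\eta+2\xi$ for every $k$. The theorem also gives $u_k(S_0)\ge w_k(p^*)-3\eta$. Since $p^*\to\bar p$ and $\eta$ is arbitrary, both remaining claims follow.
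\end{proof}

\begin{remark}
The proofs use the Markov property only through the fact that continuation play depends on a finite state that changes exactly when a pair leaves. They remain valid if strategies may also depend on the ordered list of the pairs that have traded: take that list as the state, and read $S-e$ as the list extended by $e$. Agents may thus remember who traded with whom, and in what order. The noncompetitive equilibria of \cite{RW90} rely instead on the memory of rejected offers.
\end{remark}

\section{Conclusion}\label{sec:concl}

This paper shows that in a market for one indivisible good, the noncompetitive Markov equilibria of random bilateral bargaining are a small-market phenomenon. When there are many agents and waiting is cheap, every MPE is nearly efficient, and payoffs are close on average to those of price takers. Nothing has to be assumed about how the market responds to an individual. Random matching and bounded payoffs already limit the average response.

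Three questions remain. We do not claim that the exponent $1/(16\kappa)$ is sharp, and the worst-case rate of convergence is unknown. Propositions \ref{prop:gain} and \ref{prop:protect} use the fact that all units are identical, so our proof does not cover replicas of the networks and assignment markets of \cite{AM12} and \cite{EN19}. Finally, our theorem does not cover the exchange economies of \cite{Gale00}, in which goods are divisible and agents trade repeatedly. Whether the Continuity Principle can be dispensed with there is a separate problem.

\end{document}
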